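\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cited}{Theorem}
\renewcommand{\thecited}{\Alph{cited}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\nib}{\smallskip\noindent$\bullet$\ \ }
\newcommand{\rem}{\smallskip\noindent\textit{Remark:}\ }

\begin{document}

\title{Mixing times of square ice Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that square ice with flat boundary conditions relaxes on the diffusive time scale. Square ice is the uniform distribution on Eulerian orientations of the square grid, or equivalently on its proper $3$-colorings. For an $L\times L$ region, with each site updated at unit rate, we prove that the Markov chain of Luby, Randall, and Sinclair has mixing time $L^2$ up to logarithmic factors. This is the one chain of theirs to which Wilson's sharp analysis of tilings does not apply. We also prove that the single-site Glauber dynamics has relaxation time $L^2$ up to logarithmic factors, as predicted by Henley. For arbitrary boundary conditions, including those that give alternating sign matrices, we bound the mixing time of the first chain by $O(L^3\log L)$. In place of an exact eigenfunction we use a coupling in which one surface is pushed by a weak field, and we compare the entropy cost of the push with a Gaussian tail bound at equilibrium.
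\end{abstract}

\maketitle

\section{Introduction}

A configuration of square ice is an orientation of the edges of a grid in which each vertex has two incoming and two outgoing edges. It is encoded by an integer height function on the faces, which changes by $\pm1$ between adjacent faces and reduces modulo $3$ to a proper $3$-coloring. Two Markov chains are commonly used to sample it. The \emph{local chain}, or Glauber dynamics, changes one height at a time. The \emph{tower chain} of Luby, Randall, and Sinclair \cite{LRS} may also change the heights along a horizontal or vertical segment.

Luby, Randall, and Sinclair introduced tower chains for lozenge tilings, domino tilings, and square ice, and proved that all three mix in polynomial time. Wilson \cite{Wilson} found the correct order for lozenge tilings by weighting the volume under the surface with a cosine, and his upper bound carries over to dominoes. He pointed out \cite[\S5.5]{Wilson} that the method breaks down for square ice. The weight has to be constant along each tower, and ice has towers in both directions. He also discussed \cite[\S5.6]{Wilson} Henley's prediction \cite{Henley} that local chains for rough height functions relax diffusively.

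We obtain the following results. Time is continuous, with each site updated at a rate of order one, so the $L^4\log L$ steps of \cite{Wilson} correspond to time $L^2\log L$. We call a boundary condition for a subset of $[-L,L]^2$ \emph{flat} if its heights are at most $\log L$ in absolute value.

\nib For any such region with a flat boundary condition, the tower chain mixes in time $O(L^2\log^{33}L)$ from the worst starting state (Theorem~\ref{thm:tower}). For the square this is correct up to the power of the logarithm (Theorem~\ref{thm:lower}).

\nib Under the same hypothesis the local chain has relaxation time $O(L^2\log^{50}L)$, and the exponent $2$ is again correct. Started from a surface whose heights are at most $H\geq1$ in absolute value, it mixes in time $O(HL^2\log^{50}L)$ (Theorem~\ref{thm:local}). Thus $L^{4+o(1)}$ single-site recolorings turn the checkerboard into a nearly uniform $3$-coloring with the same boundary colors.

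\nib For any region with $n$ sites and any boundary condition, the tower chain mixes in time $O(n^{3/2}\log n)$ (Theorem~\ref{thm:general}). For alternating sign matrices of order $L$ this is $O(L^3\log L)$.

\smallskip
The random walk estimate used in \cite{LRS} gives $O(L^6)$ for the tower chain in our units. Polynomial bounds for the local chain were derived by Randall and Tetali \cite{RT}, and for free boundary conditions by Goldberg, Martin, and Paterson \cite{GMP}. For the local chain on lozenge tilings, the exponent $2$ was established by Caputo, Martinelli, and Toninelli \cite{CMT} for planar boundary heights. Curved limit shapes were treated by Laslier and Toninelli \cite{LT}, and the hexagon by Aggarwal and Toninelli \cite{AT}. This line of work rests on Wilson's bound and on the determinantal structure of dimer models. Square ice has neither. As far as we know, it is the first discrete rough surface over $\Z^2$, other than the dimer models, for which the exponent has been determined.

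The main step of the proof compares two costs. By applying a weak field, we can make a stationary copy of the tower chain catch up in time $T$ with a copy that lies at height $H$ above it. The relative entropy that this costs is about $L^2H^2/T$. On the other hand, a stationary surface reaches height of order $H$ with probability about $e^{-H^2}$. When $T$ is somewhat larger than $L^2$ the field cannot have raised the lower surface much, so the upper surface must have come down.

Several ingredients are borrowed. The volume inequality of Lemma~\ref{lem:volume} is that of \cite{LRS}. Letting two ordered surfaces move independently wherever they are apart is an idea used in one dimension by Lacoin \cite{Lacoin}. Coupling by a change of measure is a known tool for diffusions \cite{ATW}. The one deep fact about square ice that we quote is an estimate for circuits in annuli \cite{DKMO}.

We fix notation and state the results that we quote in \S\ref{sec:prelim}. In \S\ref{sec:tower} we study the tower chain between an arbitrary floor and ceiling. In \S\ref{sec:flat} we prove the results for flat boundary conditions, assuming an equilibrium estimate that we then prove in \S\ref{sec:static}. We list what remains open in \S\ref{sec:conclude}. Table~\ref{tbl} summarizes the bounds.

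\begin{table}[ht]
\begin{tabular}{|l|l|l||c|c|}
\hline
boundary & chain & parameter & lower bound & upper bound\\
\hline\hline
checkerboard & tower & mixing time & $L^2/\log^4L$ & $L^2\log^{33}L$\rule{0pt}{12pt}\\
checkerboard & local & relaxation time & $L^2$ & $L^2\log^{50}L$\\
checkerboard & local & mixing time & $L^2$ & $L^3\log^{50}L$\\
arbitrary & tower & mixing time & depends on boundary & $L^3\log L$\\
\hline
\end{tabular}
\medskip
\caption{Bounds for the $L\times L$ square, with constant factors omitted. We have not tried to reduce the powers of $\log L$.}
\label{tbl}
\end{table}

\section{Preliminaries}\label{sec:prelim}

All of our Markov chains have symmetric rates, so the stationary distribution $\mu$ is uniform. If $P_t$ is the semigroup, the \emph{mixing time} is the first $t$ at which $\max_h\|P_t(h,\cdot)-\mu\|_{\TV}\leq1/4$. The \emph{relaxation time} is the reciprocal of the spectral gap, and is at most a constant times the mixing time. The letters $c$ and $C$ denote positive absolute constants whose values may change.

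A site $x\in\Z^2$ is \emph{black} if $x_1+x_2$ is even, and \emph{white} otherwise. Paths and connectivity refer to nearest neighbors unless we say otherwise. We write $B(z,\ell)$ for the box $\{x:|x-z|_\infty\leq\ell\}$, and $\bar\Lambda$ for a set $\Lambda$ together with its neighbors.

A \emph{height function} is a map $h:\Z^2\to\Z$ that is even on the black sites and has $|h(x)-h(y)|=1$ for adjacent $x$ and $y$. We put $M(h)=\sup_x|h(x)|$. The \emph{checkerboard} $\xi_0$ is $0$ on black sites and $1$ on white sites. The pointwise maximum and minimum of two height functions are height functions.

If $a\leq b$ are height functions that differ at no more than $n$ sites, we call
$$[a,b]=\{h:a\leq h\leq b\}$$
an \emph{interval on $n$ sites}, with \emph{floor} $a$ and \emph{ceiling} $b$. The \emph{volume} of $h\in[a,b]$ is $V(h)=\frac12\sum_x(h(x)-a(x))$. For a finite set $\Lambda$ and a height function $\xi$, the set $\Omega(\Lambda,\xi)$ of height functions that equal $\xi$ off $\Lambda$ is an interval on $|\Lambda|$ sites. For $\Lambda\subset B(0,L)$, the boundary condition $\xi$ is \emph{flat} if $M(\xi)\leq\log L$.

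Besides the FKG inequality we use two published theorems. The first is a special case of the theorem on circuits in annuli of Duminil-Copin, Karrila, Manolescu, and Oulamara \cite{DKMO}. Crossing estimates of this kind for square ice were first obtained in \cite{DHLRR}.

\begin{cited}\label{thm:A}
For each $k$ there are $c_k>0$ and $\ell_k$ with the following property. Let $\ell\geq\ell_k$, let $\Lambda\supset B(z,3\ell)$ be a box, or a box together with its white neighbors, and let $h$ be uniform in $\Omega(\Lambda,\xi_0)$. With probability at least $c_k$ there is a circuit in $B(z,2\ell)\setminus B(z,\ell)$ that surrounds $B(z,\ell)$ and on which $h\geq k$.
\end{cited}

The second is the discrete Brunn--Minkowski inequality of Klartag and Lehec \cite{KL}; see also \cite{HKS}.

\begin{cited}\label{thm:B}
For finite sets $A,A'\subset\Z^n$, with rounding done in each coordinate,
$$|A|\,|A'|\leq\Big|\Big\{\Big\lfloor\frac{u+u'}2\Big\rfloor:u\in A,\ u'\in A'\Big\}\Big|\cdot\Big|\Big\{\Big\lceil\frac{u+u'}2\Big\rceil:u\in A,\ u'\in A'\Big\}\Big|\ .$$
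\end{cited}

We also use a standard fact about the plane (see \cite{Timar}). If a finite set $\cK\subset\Z^2$ and its complement are both connected, then the \emph{rim} of $\cK$, meaning its set of sites adjacent to the complement, is connected when diagonal steps are allowed.

\section{The tower Markov chain}\label{sec:tower}

\subsection{Towers}

For a height function $h$ and a site $x$, the least height function above $h$ that is larger at $x$ is
$$h^x(y)=\max\big(h(y),\,h(x)+2-|y-x|_1\big)\ .$$
It is obtained by adding $2$ on the set $T(h,x)$ of sites that can be reached from $x$ by a descending path. From the formula we see that
\begin{equation}\label{eq:closed}
\text{if $g\leq h$ and $g(x)<h(x)$, then $g^x\leq h$, and so $g<h$ on all of $T(g,x)$.}
\end{equation}

Let $\Delta h(x)=\sum_{y\sim x}(h(y)-h(x))$, which lies in $\{0,\pm2,\pm4\}$. If $\Delta h(x)=4$, then $x$ is a local minimum and $T(h,x)=\{x\}$. If $\Delta h(x)=2$, then $x$ has a single lower neighbor $x+e$. The two sites beside $x+e$ are adjacent to heights $h(x)+1$ and $h(x)-1$, so they have height $h(x)$. Hence the only neighbor that can be lower than $x+e$ is $x+2e$. By induction $T(h,x)$ is a straight segment, which is called a \emph{tower}.

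The \emph{tower chain} on $[a,b]$ has an up move $h\to h^x$ with rate
$$\frac{\Delta h(x)}{4\,|T(h,x)|}\qquad\text{whenever $\Delta h(x)>0$ and $h(x)<b(x)$.}$$
By \eqref{eq:closed}, the last condition says exactly that $h^x\in[a,b]$. Down moves are defined by symmetry. So a single site flips at rate $1$, and a tower of length $k\geq2$ flips at rate $1/(2k)$. An up move is undone by the down move at the other end of the tower, so the rates are symmetric. Up to a change of time scale this is the chain of \cite{LRS}. The \emph{local chain} keeps only the single flips.

On an interval on $n$ sites, either chain jumps at total rate at most $n$. If $g\leq h$ and $g\neq h$, then by \eqref{eq:closed} there is a local minimum of $g$ at which $g<h$. Therefore $V(h)-V(g)$ single flips lead from $g$ to $h$, and both chains are irreducible.

\subsection{Monotonicity and the volume}

To \emph{synchronize} two chains at a site $x$ is to perform their up moves at $x$ together at the smaller of the two rates, to perform the faster one alone at the remaining rate, and to treat the down moves likewise. In the \emph{basic coupling} of $g_t$ and $h_t$ we synchronize at the sites where $g_t(x)=h_t(x)$, and let the moves at all other sites occur separately.

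\begin{lemma}\label{lem:monotone}
Let $g_t$ and $h_t$ be two tower chains, or two local chains, on $[a,b]$ and $[a',b']$ respectively, with $g_0\leq h_0$. In the basic coupling $g_t\leq h_t$ at least until there is a site $x$ with $h_t(x)=a(x)>a'(x)$ or $h_t(x)=b'(x)<b(x)$. In particular the order holds forever if $a\leq a'$ and $b\leq b'$.
\end{lemma}

\begin{proof}
Moves at a site where $g(x)<h(x)$ preserve the order, by \eqref{eq:closed} and its mirror image. If $g(x)=h(x)$, then $\Delta g(x)\leq\Delta h(x)$ and $T(h,x)\subset T(g,x)$. So the up move of $h$ has at least the rate of the up move of $g$, unless the ceiling blocks $h$ and not $g$. Thus $g$ moves up only together with $h$, and $g^x\leq h^x$. Down moves are symmetric.
\end{proof}

It follows that both semigroups preserve increasing functions. Letting $t\to\infty$ shows that the uniform distribution on $[a,b]$ is stochastically increasing in $a$ and $b$.

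Let $\cL$ be the generator of the tower chain. Then $\cL V(h)=\sum_xw(h,x)$, where
$$w(h,x)=\tfrac14(\Delta h(x))_+1_{h(x)<b(x)}-\tfrac14(\Delta h(x))_-1_{h(x)>a(x)}$$
is the contribution of the moves at $x$.

\begin{lemma}\label{lem:volume}
If $g\leq h$ in $[a,b]$, then $w(h,x)-w(g,x)\leq\frac14\Delta(h-g)(x)$ for each $x$. Consequently $\cL V(h)\leq\cL V(g)$.
\end{lemma}

\begin{proof}
If $g(x)<h(x)$, then $h$ is off the floor and $g$ is off the ceiling at $x$. Hence $w(h,x)\leq\frac14\Delta h(x)$ and $w(g,x)\geq\frac14\Delta g(x)$. If $g(x)=h(x)$, then $w(h,x)$ and $w(g,x)$ are the values of a single $\frac14$-Lipschitz function at the points $\Delta h(x)\geq\Delta g(x)$. This proves the first claim. The second follows because $h-g$ has finite support, so that $\sum_x\Delta(h-g)(x)=0$.
\end{proof}

For an ordered pair $g\leq h$ we write
$$u=(h-g)/2\ ,\qquad D=\{x:u(x)>0\}\ ,\qquad d=\sum_xu(x)=V(h)-V(g)\ .$$
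The function $u$ is integer-valued and changes by at most $1$ between neighbors. By Lemma~\ref{lem:volume}, $d$ is a supermartingale in any order-preserving Markov coupling of tower chains. It has no useful downward drift, so we rely on its fluctuations.

\begin{lemma}\label{lem:absorb}
Let $d$ be a function of a finite Markov chain, with values in $\{0,\dots,m\}$ and with nonpositive drift. Suppose that the downward jumps of $d$ always satisfy $\sum(\text{rate})\times(\text{size})^2\geq\kappa(d)$, where $\kappa(s)=\kappa_0s^\alpha$ with $\kappa_0>0$ and $0\le\alpha\leq1$. Then the expected time for $d$ to hit $0$ is at most $2\int_0^ms\,ds/\kappa(s)$.
\end{lemma}

\begin{proof}
The function $\psi(y)=\int_0^m\min(s,y)\,ds/\kappa(s)$ is increasing and concave on $[0,m]$, with $\psi''=-1/\kappa$. For $j>0$ we have $\psi(d+j)\leq\psi(d)+j\psi'(d)$ and $\psi(d-j)\leq\psi(d)-j\psi'(d)-j^2/(2\kappa(d))$. So $\psi(d)$ has drift at most $-1/2$ while $d>0$, and the expected time is at most $2\psi(m)$.
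\end{proof}

\subsection{Arbitrary boundary conditions}

\begin{theorem}\label{thm:general}
On any interval on $n\geq2$ sites, the mixing time of the tower chain is $O(n^{3/2}\log n)$.
\end{theorem}

\begin{proof}
Start from $g\leq h\leq g+2$, and synchronize at every site. We claim that these inequalities persist. Consider a move at a site with $u(x)=0$. It preserves $g\leq h$ by the proof of Lemma~\ref{lem:monotone}, and it preserves $h\leq g+2$ by \eqref{eq:closed} and its mirror image. At a site with $u(x)=1$ the two arguments trade places, once we regard $g+2$ as a chain on $[a+2,b+2]$.

Thus $u$ is the indicator of $D$, and $d=|D|\leq n$. The set $D$ meets at least $\sqrt d$ rows or at least $\sqrt d$ columns, so at least $\sqrt d$ of its sites have a neighbor outside $D$. At such a site $\Delta(h-g)(x)\leq-2$, so by Lemma~\ref{lem:volume} the moves at $x$ contribute at most $-1/2$ to the drift of $d$. Since jumps are integers, Lemma~\ref{lem:absorb} applies with $\kappa(s)=\sqrt s/2$. The expected coalescence time is therefore less than $3n^{3/2}$, and the two copies still differ at time $6n^{3/2}j$ with probability at most $2^{-j}$.

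Any two states are joined by at most $V(b)\leq n^2$ single flips. By the triangle inequality their distributions at time $6n^{3/2}j$ are within $n^22^{-j}$ of each other.
\end{proof}

\subsection{Thin intervals}

When the floor and ceiling are close to horizontal, the whole of $D$ can be made to fluctuate, and not only its edge.

\begin{lemma}\label{lem:thin}
Let $[a,b]$ be an interval on $n\geq2$ sites with $M(a),M(b)\leq R\leq n$. From any starting state, the tower chain is within $n^{-7}$ of $\mu$ after time $CR^4n\log n$, and the local chain is within $n^{-7}$ of $\mu$ after time $CR^6n\log^2n$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:monotone}, the distance to $\mu$ is at most $2(P_tV(b)-P_tV(a))$, so it suffices to bound this difference.

Run two tower chains from $a$ and $b$ in the basic coupling. Let $N$ be the number of local minima of $g$ that lie in $D$. Each of them flips in $g$ alone at rate $1$, which lowers $d$ by $1$. By \eqref{eq:closed}, a descending path of $g$ leads from each site of $D$ to one of these minima, and it has at most $2R$ steps. Hence $N\geq|D|/(13R^2)\geq d/(13R^3)$. Lemma~\ref{lem:absorb} with $m=nR$ bounds the expected coalescence time, from any ordered pair, by $26R^4n$. Writing $Q_t$ for the tower semigroup, we conclude that $Q_TV(b)-Q_TV(a)\leq n^{-8}$ for some $T\leq CR^4n\log n$.

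Now let $f=f_t$ be the density, relative to $\mu$, of the local chain started from $b$, and let $v(t)=\mu(f_tV)-\mu(V)$. The function $f$ is increasing, because $f_0$ is increasing and the chain is reversible. For $g\leq h$ with $g\ne h$ we have
$$Q_TV(h)-Q_TV(g)\leq n^{-8}\leq\tfrac12\big(V(h)-V(g)\big)\ .$$
Since $f\mu$ stochastically dominates $\mu$, this gives $\mu(fQ_TV)-\mu(V)\leq v/2$. Therefore
$$\frac v2\leq\mu(fV)-\mu(fQ_TV)=\int_0^T\mu\big((Q_sf)F\big)\,ds\ ,\qquad\text{where }F=-\cL V\ .$$
The function $F$ is increasing by Lemma~\ref{lem:volume}. Every move joins two comparable states, so the Dirichlet form $\cE$ of the tower chain is nonnegative on any pair of increasing functions. The integrand has derivative $-\cE(Q_sf,F)\leq0$, and so
$$\frac v2\leq T\mu(fF)=T\cE(f,V)\leq T\sum_{\text{up moves }h\to h^x}\mu(h)\big(f(h^x)-f(h)\big)\ .$$
Write each up move as a sequence of single flips, beginning at the bottom of its tower. Towers have length at most $2R+1$, so a given single flip arises in at most $4(2R+1)^2$ ways. All the increments of $f$ are nonnegative, and the same sum restricted to single flips equals $-v'(t)$. Thus $v\leq-CR^2Tv'$, and $v(t)\leq nR\exp(-t/(CR^2T))$. The chain started from $a$ is treated in the same way.
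\end{proof}

\rem The second half of this proof plays the role that the censoring inequality \cite{PW} plays for lozenge tilings in \cite{CMT}.

\section{Flat boundary conditions}\label{sec:flat}

\subsection{An equilibrium estimate}

Call a finite set $\Lambda$ an \emph{even domain} if its complement is connected and all the sites of $\bar\Lambda\setminus\Lambda$ are black. The functions in $\Omega(\Lambda,\xi_0)$ then vanish on $\bar\Lambda\setminus\Lambda$. From now on $n$ is large and
$$K=\lceil\log^4n\rceil\ .$$
A site of $\Lambda$ is \emph{steep} for $h$ if a descending path with $K$ steps starts there. For an integer $s\geq1$, we say that $h$ is \emph{$s$-typical} if $M(h)\leq K\sqrt s$ and $h$ has at most $K^2s$ steep sites.

\begin{proposition}\label{prop:static}
Let $\Lambda$ be an even domain with at most $n$ sites. For every $s\geq1$, a uniformly random $h\in\Omega(\Lambda,\xi_0)$ is $s$-typical with probability at least $1-n^{-10s}$.
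\end{proposition}

We first use this proposition, and prove it in \S\ref{sec:static}. For the rest of this section, $\Lambda'$ is the even domain made of $B(0,L)$ and its white neighbors, $n=|\Lambda'|=\Theta(L^2)$, and $\Omega'=\Omega(\Lambda',\xi_0)$. We study $\Omega=\Omega(\Lambda,\xi)$, where $\Lambda\subset\Lambda'$ and $M(\xi)\leq K$. This covers all flat boundary conditions, and also $\Omega'$ itself.

A stationary chain enters a set of states at rate at most $n$ times the measure of that set. So if $g_t$ is either chain on $\Omega'$, run in stationarity, then
\begin{equation}\label{eq:stationary}
\Pr[\text{$g_t$ fails to be $s$-typical for some $t\leq n^2$}]\leq(1+n^3)\,n^{-10s}\leq\tfrac12n^{-6s}\ .
\end{equation}

Let $m\geq K$ be even. The ceiling of $\Omega$ lies below that of $\Omega'+m$, since its maximum with $\xi_0+m$ belongs to $\Omega'+m$. The floor of $\Omega$ is at most $K$. So Lemma~\ref{lem:monotone} gives the following rule.
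\begin{equation}\label{eq:rule}
\parbox{0.8\textwidth}{A chain on $\Omega'+m$ that starts above a chain on $\Omega$ stays above it for as long as all of its own heights exceed $K$.}
\end{equation}
Bounds from below follow by applying the corresponding bounds from above to $-h$.

\begin{lemma}\label{lem:rise}
Run either chain on $\Omega$, and let $H\geq K$ and $s\geq1$. If $\max h_0\leq H$, then $\max h_t\leq H+3Ks$ for all $t\leq n^2$, except with probability $n^{-6s}$. The same holds with $M(h)$ in place of $\max h$. Moreover $\mu(M>4Ks)\leq n^{-6s}$.
\end{lemma}

\begin{proof}
Take an even $m$ with $H+Ks<m\leq H+Ks+2$. By \eqref{eq:stationary}, a stationary chain on $\Omega'+m$ stays within $Ks$ of $m$ up to time $n^2$, except with probability $\frac12n^{-6s}$. In that case it starts above $h_0$, and by \eqref{eq:rule} it stays above $h_t$.

For the last claim take $H=K$, and let $g$ be uniform in $\Omega'+m$. Given its values off $\Lambda$, the function $g$ stochastically dominates $\mu$ provided that these values are at least $\xi$. Proposition~\ref{prop:static} then gives $\mu(\max h>m+Ks)\leq2n^{-10s}$.
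\end{proof}

\begin{lemma}\label{lem:start}
There are times $T_1=O(n\log^{33}n)$ and $T_2=O(n\log^{50}n)$ such that, if $M(h_0)\leq2K^2$, then the tower chain on $\Omega$ at time $T_1$ and the local chain on $\Omega$ at time $T_2$ are within $n^{-5}$ of $\mu$.
\end{lemma}

\begin{proof}
The set $\{h\in\Omega:M(h)\leq3K^2\}$ is an interval. The chain on this interval agrees with the chain on $\Omega$ until the latter leaves it. By Lemma~\ref{lem:rise} this happens before time $n^2$ with probability at most $n^{-6}$, and the interval has measure at least $1-n^{-6}$. Now apply Lemma~\ref{lem:thin} with $R=3K^2$.
\end{proof}

\subsection{Mixing time upper bound}

\begin{theorem}\label{thm:tower}
For any $\Lambda\subset B(0,L)$ and any flat $\xi$, the tower chain on $\Omega(\Lambda,\xi)$ has mixing time $O(L^2\log^{33}L)$.
\end{theorem}

It remains to bring the height down from order $L$ to $2K^2$. The next lemma reduces it by a constant factor, in a time that does not depend on the height.

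\begin{lemma}\label{lem:push}
Let $H\geq K^2$, and run the tower chain on $\Omega'$ from a state with $\max h_0\leq H$. With probability at least $1/2$ there is a time $t\leq K^6n$ at which $\max h_t\leq H/4$.
\end{lemma}

We deduce the theorem first.

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Consider the chain on $\Omega'$, whose heights are at most $n$. Suppose that $\max h\leq H$ at some stopping time, where $H\geq K^2$. By Lemma~\ref{lem:rise} we have $\max h\leq2H$ for the next $n^2$ units of time, except with probability $n^{-6}$. Apply Lemma~\ref{lem:push}, with $2H$ in place of $H$, to $\lceil10\log n\rceil$ consecutive periods of length $K^6n$. Except with probability $2n^{-6}$, the maximum falls to $H/2$ during one of them. After at most $\log_2n$ such stages it is at most $K^2$. One more use of Lemma~\ref{lem:rise} shows that $\max h\leq K^2+3K$ at time $K^7n$, with probability $1-o(1)$.

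Next take an even $m$ with $2K<m\leq2K+2$, and start a chain on $\Omega'+m$ from its ceiling. It dominates a stationary chain, so by \eqref{eq:stationary} its heights exceed $K$ up to time $n^2$ with probability $1-o(1)$. By \eqref{eq:rule}, the chain on $\Omega$ from any starting state has $\max h\leq K^2+3K+m\leq2K^2$ at time $K^7n$, with probability $1-o(1)$. The same holds for $-h$. By Lemma~\ref{lem:start} the chain is within $o(1)$ of $\mu$ at time $K^7n+T_1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:push}]
Put
$$T=K^6n\ ,\qquad s=\lceil H^2/K^3\rceil\ ,\qquad\lambda=\frac s{Hn}\ ,\qquad d_*=\frac23\Big(\frac H{16}\Big)^3\ .$$
An $s$-typical surface $g$ has $M(g)\leq H/8$ and at most $2H^2/K$ steep sites.

Let $g_0$ be uniform in $\Omega'$. By monotonicity it is enough to prove the conclusion for the chain $h_t$ started from $\max(h_0,g_0)$. Let $\mathbf P$ be the law of the basic coupling $(g_t,h_t)_{t\leq T}$. As before, let $N_t$ be the number of local minima of $g_t$ in $D_t$. Each of them flips in $g$ alone at rate $1$. Let $\tau$ be the first time at which one of the following holds:
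\begin{center}
(i) $g_t$ is not $s$-typical;\qquad (ii) $\max h_t>2H$;\qquad (iii) $d_t\leq d_*$;\qquad (iv) $t=T$.
\end{center}
Define a second law $\mathbf Q$ by raising the rate of those $N_t$ flips from $1$ to $1+\lambda$ until time $\tau$. The order $g_t\leq h_t$ is still preserved. The rates of $h_t$ are untouched, so $h_t$ is a tower chain under $\mathbf Q$ too. By Lemma~\ref{lem:volume},
\begin{equation}\label{eq:drift}
\text{under $\mathbf Q$, the drift of $d_t$ is at most $-\lambda N_t$ for $t<\tau$.}
\end{equation}
For $t<\tau$ we also have $u_t\leq2H$. In particular $d_0\leq2Hn$ unless $\tau=0$. We now show that under $\mathbf Q$ the process almost always stops for reason (iii).

\emph{The lower surface stays typical.} From \eqref{eq:drift} we get $\lambda E_{\mathbf Q}\int_0^\tau N_t\,dt\leq2Hn$. The relative entropy of $\mathbf Q$ with respect to $\mathbf P$ is therefore
$$\big[(1+\lambda)\log(1+\lambda)-\lambda\big]\,E_{\mathbf Q}\int_0^\tau N_t\,dt\ \leq\ \frac{\lambda^2}2\cdot\frac{2Hn}\lambda\ =\ s\ .$$
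Let $A$ be the event that (i) occurs by time $T$. Under $\mathbf P$ the chain $g_t$ is stationary, so $\mathbf P(A)\leq n^{-6s}$ by \eqref{eq:stationary}. The relative entropy is at least $\mathbf Q(A)\log(1/\mathbf P(A))-\log2$. Hence
$$\mathbf Q(A)\leq\frac{s+\log2}{6s\log n}=o(1)\ .$$

\emph{The upper surface does not rise.} If $g_0$ is $s$-typical, then the upper chain starts with maximum at most $H$. By Lemma~\ref{lem:rise}, the probability that (ii) occurs by time $T$ is $o(1)$.

\emph{The volume between them decays.} For $t<\tau$ we have $|D_t|\geq d_t/(2H)\geq cH^2$, while $g_t$ has at most $2H^2/K$ steep sites. So at least half of the sites of $D_t$ are not steep. From each of these, a descending path of fewer than $K$ steps reaches a local minimum of $g_t$, and this minimum lies in $D_t$ by \eqref{eq:closed}. A given minimum is reached from at most $2K^2$ sites. Thus
$$\lambda N_t\ \geq\ \frac{\lambda|D_t|}{4K^2}\ \geq\ \frac{\lambda d_t}{8K^2H}\ \geq\ \frac{d_t}{8K^5n}\ .$$
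By \eqref{eq:drift}, $d_t\exp(t/(8K^5n))$ is a supermartingale up to time $\tau$. It follows that
$$\mathbf Q(\tau=T,\ d_T>d_*)\leq\frac{2Hn}{d_*}\,e^{-K/8}=o(1)\ .$$

So with $\mathbf Q$-probability $1-o(1)$ we have both $d_\tau\leq d_*$ and $M(g_\tau)\leq H/8$. If $u(x)=j$ at some site, then $u(y)\geq j-|y-x|_1$ for all $y$, and so
$$d\geq\sum_{r=0}^{j-1}(2r^2+2r+1)\geq\tfrac23j^3\ .$$
Hence $\max u_\tau\leq H/16$, and $\max h_\tau\leq H/8+2\cdot H/16=H/4$.
\end{proof}

\rem The upper surface may be frozen over most of the region, and we know nothing about its local statistics. This does no harm because only the lower surface is pushed. The lower surface may have frozen patches too, but their total area is much smaller than the base of a pyramid of height $H$. That is why we stop at volume $d_*$ and do not wait for coalescence.

\subsection{The local chain}

\begin{theorem}\label{thm:local}
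For any $\Lambda\subset B(0,L)$ and any flat $\xi$, the local chain on $\Omega(\Lambda,\xi)$ has relaxation time $O(L^2\log^{50}L)$. Started from $h_0$, it is within $o(1)$ of $\mu$ after time $O(M(h_0)L^2\log^{50}L)$.
\end{theorem}

\begin{proof}
Write $T=T_2$. We claim that
\begin{equation}\label{eq:peel}
\Pr[M(h_T)>M(h_0)-K]\leq n^{-4}\qquad\text{whenever }M(h_0)\geq20K\ .
\end{equation}
Let $H=M(h_0)$, and take an even $m$ with $H-2K-2\leq m\leq H-2K$. Start a local chain $h'_t$ on $\Omega'+m$ from $\max(h_0,\xi_0+m)$. Then $M(h'_0-m)\leq3K$. By Lemma~\ref{lem:rise}, except with probability $n^{-6}$, the heights of $h'_t$ remain at least $m-6K>K$ up to time $T$. In that case $h_T\leq h'_T$ by \eqref{eq:rule}. By Lemma~\ref{lem:start} and Proposition~\ref{prop:static}, we have $h'_T\leq m+K\leq H-K$ except with probability $2n^{-5}$. The same argument applies to $-h$, and \eqref{eq:peel} follows.

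Since $M(h_0)=O(L)$, repeated use of \eqref{eq:peel} brings $M$ below $20K$ within $M(h_0)/K$ periods of length $T$, with probability $1-o(1)$. Lemma~\ref{lem:start} then gives the second assertion.

For the spectral gap we use a weighted supremum norm, as in proofs of Harris's theorem \cite{HM}. Let $U(h)=4^{(M(h)/K-20)_+}$. Let $\phi$ be an eigenfunction for the spectral gap $\gamma$, so that $P_T\phi=e^{-\gamma T}\phi$ and $\mu(\phi)=0$. Scale it so that $\max|\phi|/U=1$. If $M(h)\geq21K$, then \eqref{eq:peel} and Lemma~\ref{lem:rise} give
$$\frac{|P_T\phi(h)|}{U(h)}\leq\frac{P_TU(h)}{U(h)}\leq\frac14+4^3n^{-4}+\sum_{s\geq1}4^{3(s+1)}n^{-6s}\leq\frac12\ .$$
If $M(h)<21K$, then
$$|P_T\phi(h)|\leq\sum_{h'}|P_T(h,h')-\mu(h')|\,U(h')\ .$$
The states with $M(h')\leq24K$ contribute $O(n^{-5})$ by Lemma~\ref{lem:start}. The others contribute $O(n^{-6})$ by the two tail bounds of Lemma~\ref{lem:rise}. So $|P_T\phi|\leq U/2$ everywhere, and $e^{-\gamma T}\leq1/2$.
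\end{proof}

\subsection{Lower bound for the square}

\begin{theorem}\label{thm:lower}
On $\Omega(B(0,L),\xi_0)$, the relaxation time is at least $cL^2$ for the local chain, and at least $cL^2/\log^4L$ for the tower chain.
\end{theorem}

\begin{proof}
We use the volume as a test function. Its Dirichlet form is at most $n$ for the local chain. For the tower chain it is at most $nE[2M+1]$, which is $O(nK)$ by Lemma~\ref{lem:rise}. So it suffices to show that $\Var V\geq cL^4$.

Let $\ell=\lfloor L/3\rfloor$, let $\cS$ be the infinite component of $\{h\leq3\}$, and let $A$ be the increasing event that $\cS$ misses $B(0,\ell)$. By Theorem~\ref{thm:A}, $\mu(A)\geq c$. The neighbors of $\cS$ outside $\cS$ have height $4$, so replacing $h$ by $8-h$ off $\cS$ is an involution that preserves $\cS$. Hence $E[h(x)\mid A]=4$ for $x\in B(0,\ell)$. On the other hand $\xi_0\leq2-\xi_0$, so monotonicity in the boundary condition gives $E[h(x)]\leq2-E[h(x)]$, that is, $E[h(x)]\leq1$. At all other sites $E[h(x)\mid A]\geq E[h(x)]$ by the FKG inequality. Therefore $E[V\mid A]-E[V]\geq cL^2$, and
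$$\Var V\geq\mu(A)\big(E[V\mid A]-E[V]\big)^2\geq cL^4\ .\qedhere$$
\end{proof}

\section{Gaussian tails at equilibrium}\label{sec:static}

In this section we prove Proposition~\ref{prop:static}. Throughout, $\Lambda$ is an even domain with at most $n$ sites, and $\mu$ is uniform on $\Omega(\Lambda,\xi_0)$. The variance of a height is known to be logarithmic \cite{DHLRR}, but Lemma~\ref{lem:push} needs a tail of order $e^{-H^2}$, up to logarithms in the exponent, for heights as large as the diameter. We show that large increments in disjoint boxes are as unlikely as independent rare events. We then show that a height of $H$ forces about $H^2$ such boxes.

\subsection{Black spins}

Join two black sites if they are opposite corners of a unit square, and call the resulting graph the \emph{black lattice}. Give a black site the spin $\sigma=+$ if $h\equiv0\pmod4$, and $\sigma=-$ otherwise.

For a box $B(z,\ell)$, let $\cS$ be the infinite component of what remains of $\Z^2$ after we delete the black sites of $B(z,3\ell)$ with spin $+$. We say that the box is \emph{shielded} if it is disjoint from $\cS$. This is an increasing event of the spins in $B(z,3\ell)$. When it occurs, the box lies in one component $\cK\subset B(z,3\ell)$ of $\Z^2\setminus\cS$, which we call its \emph{cell}. The rim of the cell consists of black sites with spin $+$, and it is connected in the black lattice. So $h$ is constant on the rim.

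\begin{lemma}\label{lem:shield}
There are $c>0$ and $\ell_*$ such that for $\ell\geq\ell_*$ and any $z$, conditional on the black spins outside $B(z,3\ell)$, the box $B(z,\ell)$ is shielded with probability at least $c$.
\end{lemma}

\begin{proof}
We need the positive association of the black spins, which is due to Glazman and Peled \cite{GP} and Lis \cite{Lis}. We recall the argument. Give each white site a spin according to whether $h$ is $1$ or $3$ modulo $4$. When the black corners of a unit square have different spins, call its white diagonal a \emph{wall}. The two ends of a wall lie in $\Lambda$ and have equal spins. Conversely, spins that obey this rule determine increments of $\pm1$ that sum to zero around each square. If they agree with the spins of $\xi_0$ on the connected set $\Z^2\setminus\Lambda$, they come from exactly one element of $\Omega(\Lambda,\xi_0)$. So the probability of $\sigma$ is proportional to $2^{-r(\sigma)}$, where $r(\sigma)$ is the number of edges in a spanning forest of the walls.

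The faces of the graph of walls correspond to the clusters of $\sigma$. By Euler's formula,
$$-r(\sigma)=\beta(\{\sigma=+\})+\beta(\{\sigma=-\})+\text{const}\ ,$$
where $\beta(A)$ is the dimension of the cycle space of the subgraph induced by $A$ in a fixed large piece of the black lattice. The cycle space of $A\cap A'$ is the intersection of those of $A$ and $A'$, and the cycle space of $A\cup A'$ contains their sum. Hence $\beta$ is supermodular, and the weights $2^{-r(\sigma)}$ satisfy the FKG lattice condition.

Put these weights on the spins of a large box that contains $\Lambda$ and $B(z,3\ell+10)$, with spin $+$ outside it. Our distribution is obtained by conditioning on $\sigma=+$ off $\Lambda$. By the lattice condition, the probability in the lemma can only decrease if we drop this conditioning inside $B(z,3\ell)$, and then set all other spins of the large box to $-$. The spins in $B(z,3\ell)$ are then distributed like those of $h'+2$, where $h'$ is uniform in $\Omega(Q,\xi_0)$ and $Q$ is $B(z,3\ell)$ together with its white neighbors. By Theorem~\ref{thm:A}, with probability at least $c$ a circuit on which $h'\geq2$ surrounds $B(z,\ell)$. In that case every path from $B(z,\ell)$ to infinity meets a site of $B(z,3\ell)$ where $h'=2$, and the box is shielded.
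\end{proof}

The following bound is of a familiar kind, and we include it for completeness.

\begin{lemma}\label{lem:log}
We have $\mu(M>C\log n)\leq1/n$.
\end{lemma}

\begin{proof}
Fix $x\in\Lambda$, and let $\rho\leq n$ be its $\ell^\infty$ distance from the complement of $\Lambda$. Delete all black sites with spin $-$ from $\Z^2$, and let $\cS'$ be the infinite component of what remains. It contains the complement of $\Lambda$, and $|h|\leq1$ on it. If $x\notin\cS'$, then $h$ is constant and equal to $\pm2$ on the rim of the component of $\Z^2\setminus\cS'$ that contains $x$. Let $\Lambda_1$ be this component with its rim removed, and let $\Lambda_1$ be empty if $x\in\cS'$. Then $\Lambda_1$ is an even domain, determined by the heights outside it. Given those heights, $h$ is uniform on $\Lambda_1$ with constant boundary value $\pm2$. If $x\notin\Lambda_1$, then $|h(x)|\leq2$ and we stop. Otherwise we subtract the boundary value and repeat in $\Lambda_1$.

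Suppose that $\rho\geq4\ell_*$. Let $z\notin\Lambda$ be nearest to $x$, and let $\ell=\lfloor\rho/4\rfloor$. With probability at least $c$ the box $B(z,\ell)$ is shielded. The rim of its cell then meets the complement of $\Lambda$, which is connected and unbounded and contains $z$. So the whole rim lies in $\cS'$. Since $x$ is outside the cell, the rim also contains a site within distance $\rho-\ell$ of $x$.

Thus $\rho$ never increases, and while $\rho\geq4\ell_*$ each round multiplies it by at most $7/8$ with conditional probability at least $c$. Except with probability $n^{-2}$, within $C\log n$ rounds we have either stopped or reached $\rho<4\ell_*$. In both cases $|h(x)|\leq C\log n$. Now sum over $x$.
\end{proof}

\subsection{Many large increments}

\begin{lemma}\label{lem:many}
There is an integer $J=\Theta(\log^2n)$ with the following property. Let the boxes $B(z_i,3\ell_i)$, $1\leq i\leq s$, be disjoint, with $\ell_i\geq\ell_*$, and let $x_i,y_i\in\bar\Lambda\cap B(z_i,\ell_i)$. Then
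$$\mu\big(h(x_i)-h(y_i)\geq J\text{ for all }i\big)\leq n^{-13s}\ .$$
\end{lemma}

\begin{proof}
Let $v=(h-\xi_0)/2$, and for integer $t$ let
$$p(t)=\mu\big(v(x_i)-v(y_i)\geq t\text{ for all }i\big)\ .$$

We first show that $p(1)\leq e^{-cs}$. Suppose that $B(z_i,\ell_i)$ is shielded, with cell $\cK$ and with height $m$ on the rim. If $\cK$ meets the complement of $\Lambda$, then so does its rim, and $m=0$. So in all cases, replacing $h$ by $2m-h$ on $\cK\cap\Lambda$ gives an element of $\Omega(\Lambda,\xi_0)$. This reflection preserves all black spins and reverses the sign of $h(x_i)-h(y_i)$. Reflections for different $i$ act on disjoint sets. Hence, given $\sigma$, the probability that $h(x_i)>h(y_i)$ for every $i$ is at most $2^{-X}$, where $X$ is the number of shielded boxes. By Lemma~\ref{lem:shield}, $p(1)\leq E[2^{-X}]\leq(1-c/2)^s$.

Next we show that $p$ is log-concave. (Log-concavity of single heights goes back to Sheffield \cite{Sheffield}.) The possible $v$ are the integer functions that vanish off $\Lambda$ and satisfy $0\leq v(x)-v(y)\leq1$ for each black site $x$ and each neighbor $y$ of $x$. An inequality $v(x)-v(y)\geq t$ with $t$ an integer is preserved when we round all coordinates down, or all coordinates up. Apply Theorem~\ref{thm:B} to the events that define $p(t-1)$ and $p(t+1)$. Both sets of rounded midpoints lie in the event that defines $p(t)$, so $p(t-1)p(t+1)\leq p(t)^2$.

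By Lemma~\ref{lem:log} there is a positive integer $t_0=O(\log n)$ with $p(-t_0)\geq1-1/n$. Since $p$ is nonincreasing and log-concave, for $t\geq1$ we get
$$p(t)\leq\Big(\frac{p(1)}{p(-t_0)}\Big)^{(t-1)/(t_0+1)}\leq\exp\Big(-\frac{cs(t-1)}{\log n}\Big)\ .$$
The probability in the lemma is at most $p(\lfloor J/2\rfloor)$, so a large multiple of $\log^2n$ will serve for $J$.
\end{proof}

\subsection{Counting the boxes}

\begin{proof}[Proof of Proposition~\ref{prop:static}]
Call an ordered pair $(x,y)$ of sites of $\bar\Lambda$ a \emph{drop} if $|h(x)-h(y)|\geq J$, and give it the box $B(x,3|x-y|_\infty)$. For a drop we have $|x-y|_\infty\geq J/2\geq\ell_*$. Let $S$ be the largest number of drops with disjoint boxes. There are at most $2(5n)^2\leq n^3$ ways to choose a pair and the sign of its increment. So Lemma~\ref{lem:many} gives $\mu(S\geq s)\leq n^{-10s}$. It remains to show that $h$ is $s$-typical whenever $S<s$.

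For $x\in\Lambda$, let $\rho(x)$ be the least value of $|x-y|_\infty$ over drops $(x,y)$. Put $\rho(x)=\infty$ if there is no drop with $|x-y|_\infty\leq n$. Among the sites with $\rho(x)\leq\ell$, take a maximal set whose mutual distances exceed $6\ell$. Their drops have disjoint boxes, so this set has at most $S$ elements. Hence
\begin{equation}\label{eq:count}
|\{x\in\Lambda:\rho(x)\leq\ell\}|\leq C\ell^2S\ .
\end{equation}
A descending path that starts in $\Lambda$ cannot leave $\bar\Lambda$, since $h=0$ on $\bar\Lambda\setminus\Lambda$ and $h\geq0$ beyond it. As $K\geq J$, every steep site has $\rho(x)\leq J$. So there are at most $CJ^2S\leq K^2s$ steep sites.

To bound the heights, sum \eqref{eq:count} over dyadic values of $\ell$ to get
$$\sum_{x\in\Lambda}\rho(x)^{-2}\leq CS\log n\ .$$
Let $x_0\in\Lambda$ and $H=|h(x_0)|$. Consider a self-avoiding path from $x_0$, stopped when it leaves $\Lambda$. It has at most $n$ steps and ends at height $0$. So it contains $\lfloor H/(2J)\rfloor$ consecutive pieces along each of which the height changes by $2J$. If such a piece has $m$ steps, then each of its first $m$ sites forms a drop with one of the two endpoints, and so has $\rho(x)\leq m$. Therefore the sum of $1/\rho(x)$ along the path is at least $\lfloor H/(2J)\rfloor$.

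Now let the path be a lattice approximation to a ray in a uniformly random direction. It visits $x$ with probability $\theta(x)\leq C/(1+|x-x_0|)$, and $\theta(x)=0$ beyond distance $n$. Thus $\sum_x\theta(x)^2\leq C\log n$. By the Cauchy--Schwarz inequality,
$$\Big\lfloor\frac H{2J}\Big\rfloor\leq\sum_{x\in\Lambda}\frac{\theta(x)}{\rho(x)}\leq C\sqrt S\,\log n\ .$$
So $H\leq C\sqrt s\,\log^3n\leq K\sqrt s$, as required.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

\nib Our bounds determine the exponent but not the logarithmic factors. By analogy with lozenge tilings, we expect both chains on the square to have relaxation time of order $L^2$ and mixing time of order $L^2\log L$.

\nib For the local chain we obtain the exponent $2$ for the relaxation time and for nearly flat starting states, but only the exponent $3$ for mixing from the worst starting state. The comparison in Lemma~\ref{lem:thin} needs short towers, and we cannot show that they remain short while a surface of macroscopic height comes down.

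\nib The equilibrium input to Theorem~\ref{thm:tower} is Proposition~\ref{prop:static}, whose proof reflects the surface in a horizontal plane. The natural route to tilted boundary conditions is an analogous bound on the fluctuations about a tilted plane, which we do not know how to prove. For these boundary conditions, and for alternating sign matrices, Theorem~\ref{thm:general} is the best bound that we have.

\begin{thebibliography}{99}

\bibitem{AT} A. Aggarwal and F. Toninelli. Mixing times for Glauber dynamics of lozenge tilings of the hexagon. arXiv:2605.26664, 2026.

\bibitem{ATW} M. Arnaudon, A. Thalmaier, and F.-Y. Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. \emph{Bull. Sci. Math.} 130, 2006.

\bibitem{CMT} P. Caputo, F. Martinelli, and F. L. Toninelli. Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach. \emph{Comm. Math. Phys.} 311, 2012.

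\bibitem{DHLRR} H. Duminil-Copin, M. Harel, B. Laslier, A. Raoufi, and G. Ray. Logarithmic variance for the height function of square-ice. \emph{Comm. Math. Phys.} 396, 2022.

\bibitem{DKMO} H. Duminil-Copin, A. Karrila, I. Manolescu, and M. Oulamara. Delocalization of the height function of the six-vertex model. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem{GP} A. Glazman and R. Peled. On the transition between the disordered and antiferroelectric phases of the 6-vertex model. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{GMP} L. A. Goldberg, R. Martin, and M. Paterson. Random sampling of 3-colorings in $\Z^2$. \emph{Random Structures Algorithms} 24, 2004.

\bibitem{HM} M. Hairer and J. C. Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. In \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011.

\bibitem{HKS} D. Halikias, B. Klartag, and B. A. Slomka. Discrete variants of Brunn--Minkowski type inequalities. \emph{Ann. Fac. Sci. Toulouse Math.} 30, 2021.

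\bibitem{Henley} C. L. Henley. Relaxation time for a dimer covering with height representation. \emph{J. Statist. Phys.} 89, 1997.

\bibitem{KL} B. Klartag and J. Lehec. Poisson processes and a log-concave Bernstein theorem. \emph{Studia Math.} 247, 2019.

\bibitem{Lacoin} H. Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. \emph{Ann. Probab.} 44, 2016.

\bibitem{LT} B. Laslier and F. Toninelli. The mixing time of the lozenge tiling Glauber dynamics. arXiv:2207.01444, 2022.

\bibitem{Lis} M. Lis. Spins, percolation and height functions. \emph{Electron. J. Probab.} 27, 2022.

\bibitem{LRS} M. Luby, D. Randall, and A. Sinclair. Markov chain algorithms for planar lattice structures. \emph{SIAM J. Comput.} 31, 2001.

\bibitem{PW} Y. Peres and P. Winkler. Can extra updates delay mixing? \emph{Comm. Math. Phys.} 323, 2013.

\bibitem{RT} D. Randall and P. Tetali. Analyzing Glauber dynamics by comparison of Markov chains. \emph{J. Math. Phys.} 41, 2000.

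\bibitem{Sheffield} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.

\bibitem{Timar} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.

\bibitem{Wilson} D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14, 2004. arXiv:math/0102193.

\end{thebibliography}

\end{document}
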